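\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newcommand{\tn}[1]{{\left\vert\kern-0.25ex\left\vert\kern-0.25ex\left\vert #1\right\vert\kern-0.25ex\right\vert\kern-0.25ex\right\vert}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\U}{\mathcal{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\subjclass[2020]{46B03, 46B20, 46B26}
\title[Averaging and density of smooth norms]{A counterexample in averaging and density of smooth norms in Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Strict convexity, G\^ateaux smooth norms, Asplund averaging, approximation of norms, trees}

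\begin{document}

\begin{abstract}
We construct a Banach space which has an equivalent G\^ateaux smooth norm and an equivalent strictly convex norm, but no equivalent norm with both properties. This answers in the negative a question going back to M.M. Day's work of 1955, and shows that the hypothesis on the dual space in Asplund's averaging theorem cannot be weakened to smoothness. The same space settles the density problem for G\^ateaux smooth norms: they form a nonempty, nowhere dense set of equivalent norms.

The space is Asplund, has density continuum, and is obtained in ZFC. Its building block is a smooth norm in $c_0$ whose dual sphere contains a segment.
\end{abstract}
\maketitle

\section{Introduction}

This article answers two questions about the two most basic geometric properties of a norm. All spaces are real.

\begin{definition}
Let $\|\cdot\|$ be a norm in a Banach space $X$.
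\begin{itemize}
\item[-] It is \emph{strictly convex} if its unit sphere contains no nondegenerate segment.
\item[-] It is \emph{smooth} if it is G\^ateaux differentiable at every $x\neq 0$.
\end{itemize}
\end{definition}

Day \cite{Day55} introduced and compared three classes of spaces: those with an equivalent strictly convex norm, those with an equivalent smooth norm, and those with an equivalent norm having both properties. The first question is whether the third class is the intersection of the other two. The second is whether the existence of one smooth norm implies that every equivalent norm can be approximated by smooth ones. It belongs to the problem of approximating convex bodies by smooth and strictly convex bodies, which starts with Klee \cite{Kle59}.

Both answers are positive if smoothness is replaced by the stronger assumption that $X^*$ has an equivalent strictly convex dual norm. This follows from Asplund's averaging method \cite{Asp67}, or from its Baire category version due to Fabian, Zaj\'\i\v cek and Zizler \cite{FZZ82}; see \cite[Section II.4]{DGZ93}, and \cite{CHLY26} for recent results of this kind on Klee's problem. The first answer is also positive if $X$ admits a bounded linear injection into some $c_0(\Gamma)$, because $c_0(\Gamma)$ belongs to Day's third class.

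Talagrand \cite{Tal86} showed that the dual assumption is really stronger: it fails for $C[0,\omega_1]$, which has a smooth norm. However, this space has a norm which is even $C^1$-smooth and locally uniformly rotund \cite{HP14}. Haydon's spaces $C_0(T)$ over trees do not answer the first question either, since the strictly convexifiable ones inject into some $c_0(\Gamma)$ \cite{Hay99}. To the best of our knowledge, both questions have remained open in general. We answer both in the negative.

\begin{thmx}\label{A}
There exists an Asplund space $X$ of density continuum such that:
\begin{itemize}
\item[(i)] $X$ has an equivalent smooth norm;
\item[(ii)] $X$ has an equivalent strictly convex norm;
\item[(iii)] no equivalent norm in $X$ is both smooth and strictly convex.
\end{itemize}
\end{thmx}

We give the set of equivalent norms the topology of uniform convergence on bounded sets.

\begin{thmx}\label{B}
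In the space $X$ of Theorem \ref{A}, no strictly convex equivalent norm is a limit of smooth norms. The smooth norms form a nonempty, nowhere dense subset of the set of equivalent norms in $X$.
\end{thmx}

Our starting point is Theorem D of H\'ajek and Quilis \cite{HQ23}, which provides a $C^\infty$-smooth norm in $c_0$ with a segment in its dual sphere (G\^ateaux smooth examples go back to \cite{Kle59}). Their idea is to round off the corners of a non-smooth norm with an error that decreases along the coordinates. A corner then survives in the dual, although no vector of $c_0$ detects it. We use this decreasing error for a new purpose: it leaves enough room for certain shifts to be contractions of a smooth norm. We obtain a copy $E$ of $c_0$ and seven operators which contract both a smooth norm and a seminorm that is strictly convex in a given direction $d$.

Next we place a copy of $E$ at each node of a tree, and link the copies by these operators. The smooth norm and the seminorm give (i) and (ii) respectively. On the other hand, a pressing down argument shows that, at some node, the derivatives of an \emph{arbitrary} smooth norm must be invariant under the operators. This produces a segment of direction $d$ in the sphere.

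Several tools are borrowed. Trees of well ordered sets of reals go back to Kurepa, pressing down on trees and recursion along ladders to Todor\v cevi\'c \cite{Tod81,Tod07}, and the use of trees against all renormings at once to Haydon \cite{Hay99}. The strictly convex function of measures in Proposition \ref{smooth} is of the type used in \cite{Hay99,Smi09}. The detection of local peaks with Day's norm in Proposition \ref{rotund} follows an idea of Dashiell and Lindenstrauss \cite{DL73}.

Section 2 collects standard results and two elementary lemmas. In section 3 we construct $E$. In section 4 we define $X$ and prove Theorems \ref{A} and \ref{B}.

\section{Notation and Preliminary results}

For a seminorm $p$ put $Q_p(x,y)=2p(x)^2+2p(y)^2-p(x+y)^2$. This quantity is nonnegative, and it vanishes exactly when $p$ is constant on the segment $[x,y]$. If $p^2=\sum_k c_kp_k^2$ with all $c_k>0$, then $Q_p=\sum_kc_kQ_{p_k}$. Hence every $p_k$ is constant on each segment on which $p$ is constant.

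We will use the following known facts. For (F1)--(F4) see \cite{DGZ93}. Fact (F5) is the theorem of Rod\'e and Godefroy, see \cite{God87}.

\begin{itemize}
\item[(F1)] (\v Smulyan) Let $f$ be the G\^ateaux derivative of a norm $\|\cdot\|$ at $x\ne0$. For every vector $h$ and every $\varepsilon>0$ there is $\delta>0$ such that $|g(h)-f(h)|<\varepsilon$ whenever $\|g\|^*\leq1$ and $g(x)\geq\|x\|-\delta$.
\item[(F2)] (Ekeland) A continuous, G\^ateaux differentiable function on a Banach space which is bounded below has a minimizing sequence along which its derivative tends to $0$ in norm.
\item[(F3)] (Day) Every $c_0(\Gamma)$ has an equivalent strictly convex norm $D$ such that $D(a)\leq D(b)$ whenever $|a|\leq|b|$.
\item[(F4)] Let $G$ be an even, continuous, convex and G\^ateaux differentiable function with $G(0)=0$ and $\{G\leq1\}$ bounded. Then $\{G\le 1\}$ is the unit ball of an equivalent smooth norm. (Every supporting functional at a boundary point $x$ is a multiple of $G'(x)$.)
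\item[(F5)] If the dual unit ball of a Banach space $Y$ has a norm separable subset on which every $y\in Y$ attains its norm, then $Y^*$ is separable.
\end{itemize}

Both of our smooth norms come from the next lemma, which is a form of Danskin's formula for the derivative of a maximum.

\begin{lemma}\label{max}
Let $K$ be a compact Hausdorff space, $Y$ a Banach space, and $\Phi\colon K\times Y\to\R$. Suppose that the functions $\Phi(k,\cdot)$ are convex, G\^ateaux differentiable, and Lipschitz on bounded sets uniformly in $k$. Suppose also that every $\Phi(\cdot,y)$ is upper semicontinuous and attains its maximum at exactly one point. Then $G(y)=\max_k\Phi(k,y)$ is convex, continuous and G\^ateaux differentiable.
\end{lemma}
\begin{proof}
Convexity and continuity are clear. Fix $y,h\in Y$, and let $k_\tau$ be the maximizer for $y+\tau h$. As $\tau\to0$ we have $\Phi(k_\tau,y)\to G(y)$. Therefore $k_\tau\to k_0$, by compactness, upper semicontinuity and uniqueness. For $0<\tau<\theta$,
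$$\frac{G(y+\tau h)-G(y)}{\tau}\leq\frac{\Phi(k_\tau,y+\tau h)-\Phi(k_\tau,y)}{\tau}\leq\frac{\Phi(k_\tau,y+\theta h)-\Phi(k_\tau,y)}{\theta}.$$
Let $\tau\to0$ and then $\theta\to0$. We find that the directional derivative of $G$ at $y$, which is sublinear, is dominated by the derivative of $\Phi(k_0,\cdot)$ at $y$, which is linear. So the two coincide.
\end{proof}

\begin{lemma}\label{day}
Let $Y$ be a Banach space. For each $k\in\N$ let $\{p_\gamma\}_{\gamma\in\Gamma_k}$ be an equicontinuous family of seminorms such that $(p_\gamma(x))_\gamma\in c_0(\Gamma_k)$ for all $x\in Y$. If there is no nondegenerate segment on which all these seminorms are constant, then $Y$ has an equivalent strictly convex norm.
\end{lemma}
\begin{proof}
With $D$ as in (F3), $q_k(x)=D((p_\gamma(x))_{\gamma\in\Gamma_k})$ is a continuous seminorm. For small enough $c_k>0$, the formula $(\|x\|^2+\sum_kc_kq_k(x)^2)^{1/2}$ defines an equivalent norm. Suppose that it is constant on $[x,y]$. Then so is every $q_k$.

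Fix $k$, and let $a,b,c\in c_0(\Gamma_k)$ be the values of $(p_\gamma)_\gamma$ at $x$, $y$ and $\frac{x+y}2$. We have $D(a)=D(b)=D(c)$ and $0\leq c\leq\frac{a+b}2$, so $a=b$. Then $c\leq\frac{a+c}2\leq a$, which gives $c=a$. Thus every $p_\gamma$ is constant on $[x,y]$, and $x=y$.
\end{proof}

\section{A smooth norm in $c_0$ with prescribed contractions}

Let $F=\R^3$, with canonical basis $e_1,e_2,e_3$ and Euclidean norm $|\cdot|$. Whenever $\{i,j,k\}=\{1,2,3\}$, put
$$\psi_{ij}=e_i^*-\tfrac13e_j^*-\tfrac23e_k^*,\qquad A_{ij}z=\psi_{ij}(z)e_i.$$
Each $A_{ij}$ is a projection onto $\R e_i$ which vanishes at $e_1+e_2+e_3$. Define
$$\sigma(z)=\max_{i\neq j}\left(\psi_{ij}(z)^2+\tfrac19|z-A_{ij}z|^2\right)^{1/2}.$$
This is a maximum of six Euclidean norms, so $\sigma^2$ is a strictly convex function. At $z=e_l$, the terms with $i=l$ equal $1$ and the others are at most $\frac79$. Hence $\sigma(e_l)=1$, and consequently $\sigma(A_{ij}z)=|\psi_{ij}(z)|\leq\sigma(z)$.

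Let $c(F)$ be the space of convergent sequences $v=(v_n)_{n\geq1}$ in $F$, with the norm $\|v\|_\infty=\sup_n\sigma(v_n)$. We write $v_\infty=\lim_nv_n$, and $\overline z$ for the constant sequence with value $z$. Put
$$E=\R\times c(F),\qquad E_0=\{0\}\times c(F).$$
The space $E$ is isomorphic to $c_0$. Consider the operators
$$U_0(a,v)=(a,0),\qquad U_{ij}(a,v)=\big(a,(ae_i,A_{ij}v_1,A_{ij}v_2,\dots)\big).$$
Let $\U_0=\{U_0\}$ and $\U_i=\{U_{ij}\colon j\neq i\}$ for $i=1,2,3$, and let $\U$ be the set of all seven operators. Finally, define
$$\xi_0=(1,0),\qquad \xi_i=(1,\overline{e_i})\quad(i=1,2,3),\qquad d=\tfrac13(\xi_1+\xi_2+\xi_3)-\xi_0\in E_0,$$
and the continuous seminorm $S(a,v)=\sigma(v_\infty)$.

\begin{lemma}\label{algebra}
The following hold.
\begin{itemize}
\item[(a)] $U\xi_i=\xi_i$ for $U\in\U_i$ and $0\leq i\leq3$, and $Ud=0$ for all $U\in\U$.
\item[(b)] $S\circ U\leq S$ for all $U\in\U$, and $\tau\mapsto S(\xi+\tau d)^2$ is strictly convex for all $\xi\in E$.
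\item[(c)] Let $0\leq i\leq 3$ and $\lambda\in E^*$. If $\lambda\circ U=\lambda$ for all $U\in\U_i$, then $\lambda$ vanishes on $E_0$.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (a) and (b), and part (c) for $i=0$, follow directly from the definitions. Let $i\geq1$ and write $\lambda(0,v)=\sum_n\lambda_n(v_n)+\lambda_\infty(v_\infty)$, where $\lambda_n,\lambda_\infty\in F^*$ and $\sum_n\|\lambda_n\|<\infty$. The second component of $U_{ij}^n(0,v)$ consists of $n$ zeros followed by $A_{ij}v_1,A_{ij}v_2,\dots$. Therefore
$$\lambda(0,v)=\lim_n\lambda\big(U_{ij}^n(0,v)\big)=\lambda_\infty(e_i)\psi_{ij}(v_\infty).$$
This holds for both $j\neq i$, and the two functionals $\psi_{ij}$ are different. So $\lambda_\infty(e_i)=0$, and $\lambda(0,v)=0$.
\end{proof}

We now round off the supremum norm, with an error that is at least halved by each shift.

\begin{proposition}\label{fibre}
There is an equivalent smooth norm $N$ in $E$ such that $N\circ U\leq N$ for all $U\in\U$.
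\end{proposition}
\begin{proof}
Let $\omega(z)$ be the squared Euclidean distance from $z\in F$ to $\{\sigma\leq1\}$. This function is even, convex and $C^1$-smooth. It lies between two positive multiples of $((\sigma(z)-1)^+)^2$, so there is $L\geq1$ with $\omega\circ A_{ij}\leq L\omega$ for all $i\neq j$. Put
$$\Omega(v)=\sum_{n=1}^\infty(2L)^{-n}\omega(v_n),\qquad v\in c(F).$$
Then $\Omega$ is even, convex, G\^ateaux differentiable and Lipschitz on bounded sets. It vanishes exactly when $\|v\|_\infty\leq1$.

Let $K$ be the unit ball of $c(F)^*$ with the weak$^*$ topology. Take a dense sequence $\{y_n\}$ in the unit ball of $c(F)$, and set $q(\varphi)=\sum_{n\ge1}2^{-n}\varphi(y_n)^2$. The function $q\colon K\to[0,1]$ is continuous and strictly convex. Define
$$\Psi(v)=\max_{\varphi\in K}\Big(\varphi(v)-2\|\varphi\|+\big(2-q(\varphi)\big)\Omega(v)\Big).$$
The expression being maximized is convex in $v$ and upper semicontinuous in $\varphi$. If $\Omega(v)>0$, it is strictly concave in $\varphi$. If $\Omega(v)=0$, then $\|v\|_\infty\leq1$ and its only maximizer is $\varphi=0$. By Lemma \ref{max}, $\Psi$ is convex, continuous and G\^ateaux differentiable. It is also even, and
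\begin{equation}\label{sandwich}
(\|v\|_\infty-2)^++\Omega(v)\leq\Psi(v)\leq(\|v\|_\infty-2)^++2\Omega(v).
\end{equation}
By (F4), $B=\{(a,v)\colon a^2+\Psi(v)\leq1\}$ is the unit ball of an equivalent smooth norm $N$.

Clearly $U_0B\subset B$. Let $(a,v)\in B$ and $(a,v')=U_{ij}(a,v)$. Since $\sigma(ae_i)=|a|\leq1$, we have $\|v'\|_\infty\leq\max\{1,\|v\|_\infty\}$ and $\Omega(v')\leq\frac12\Omega(v)$. Now \eqref{sandwich} gives $\Psi(v')\leq\Psi(v)$, so $(a,v')\in B$.
\end{proof}

\begin{remark}
As in \cite{HQ23}, the dual norm $N^*$ is not strictly convex, and here this is forced by the operators. Let $\lambda_j(a,v)=\psi_{1j}(v_\infty)$ for $j=2,3$. Every $\lambda\in[\lambda_2,\lambda_3]$ satisfies $\lambda\circ U_{1j}=\lambda_j$. Hence $N^*(\lambda)\geq\max_jN^*(\lambda_j)$, and $N^*$ is constant on this segment.
\end{remark}

From now on $E$ carries the norm $N$. We also fix an operator $R\colon E\to E$ with
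\begin{equation}\label{R}
\|R\|\leq1,\qquad S\circ R=0,\qquad\ker R=\R d.
\end{equation}
For instance, take a bounded sequence $\{\varphi_n\}$ in $E^*$ with $\bigcap_n\ker\varphi_n=\R d$, and let $R\xi$ be a small fixed multiple of $\big(0,(n^{-1}\varphi_n(\xi)e_1)_n\big)$.

\section{Smoothness and strict convexity}

We first describe the tree and the space. We then construct the two renormings, and finally show that they cannot be combined.

\subsection{The tree $T$}

Let $T$ be the set of all compact subsets of $[0,1)$ which contain $0$ and are well ordered by the usual order of $\R$. These sets are countable, so $T$ has cardinality continuum. Put $\rho(t)=\max t$, and write $s\preceq t$ if $s=t\cap[0,\rho(s)]$. Then $T$ is a tree with root $o=\{0\}$, and each node has countably many predecessors. We use interval notation for $\preceq$, and put $T_u=\{s\colon s\succeq u\}$. Since nodes are closed sets, any two nodes $s,t$ have a greatest common lower bound $s\wedge t$.

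The immediate successors of $s$ are the nodes $s\cup\{\alpha\}$ with $\rho(s)<\alpha<1$. A node $t\neq o$ with no immediate predecessor is a \emph{limit node}, and the remaining nodes are \emph{isolated}. For each rational $q$, the nodes $s\cup\{\alpha\}$ with $\rho(s)\leq q<\alpha$ form an antichain. Adding the antichain $\{o\}$, we can write the set of isolated nodes as a union of antichains $\Gamma_1,\Gamma_2,\dots$.

The intervals $(r,t]$, together with $\{o\}$, form a base of compact open sets for a Hausdorff topology on $T$. The space $T$ is locally compact and scattered, so $C_0(T)^*=\ell_1(T)$. The set $T_u$ is open whenever $u$ is isolated.

Partition $(0,1)$ into seven sets indexed by $\U$, each of them uncountable in every interval. (Divide the cosets of $\mathbb Q$ into seven uncountable classes.) The \emph{label} of an isolated node $u\neq o$ is the operator whose set contains $\rho(u)$.

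Let $t$ be a limit node. For $s\prec t$, let $u$ be the immediate successor of $s$ below $t$, and call $\rho(u)-\rho(s)$ the \emph{gap} of $t$ at $s$. We say that $s$ is a \emph{step} of $t$ if this gap is strictly larger than the gap at every node of $(s,t)$. The gaps are positive and their sum is at most $1$. Hence, for every $r\prec t$, there is a last node of $[r,t)$ at which the gap is maximal over $[r,t)$, and this node is a step. For the same reason, each step is preceded by only finitely many steps. So the steps of $t$ form a sequence $t_1\prec t_2\prec\cdots$ which converges to $t$.

The following is the combinatorial property of $T$ that we need.

\begin{lemma}\label{press}
Suppose that each limit node $t$ is assigned a node $r(t)\prec t$, a number $n(t)\in\N$, an operator $U(t)\in\U$ and a countable set $C(t)\subset T$. Then there are limit nodes $s\prec t$ such that:
\begin{itemize}
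\item[(a)] $r(s)=r(t)$ and $n(s)=n(t)$;
\item[(b)] $s$ is a step of $t$;
\item[(c)] the immediate successor of $s$ below $t$ has label $U(s)$ and does not belong to $C(s)$.
\end{itemize}
\end{lemma}
\begin{proof}
We construct nodes $o=p_0\prec p_1\prec\cdots$ and numbers $1=b_0>b_1>\cdots$ with $\rho(p_k)<b_k$. At stage $k$ we treat one pair $(r,n)$ with $r\preceq p_k$ and $n\in\N$. As each node has countably many predecessors, we can arrange that every pair $(r,n)$ with $r$ below some $p_j$ is treated at some stage.

If there is a limit node $s\succ p_k$ with $\rho(s)<b_k$, $r(s)=r$ and $n(s)=n$, let $s_k$ be such a node, and call the stage successful. Otherwise let $s_k=p_k$. Choose $\alpha_k$ with
$$\tfrac12\big(\rho(s_k)+b_k\big)<\alpha_k<b_k,$$
and put $p_{k+1}=s_k\cup\{\alpha_k\}$. At a successful stage, choose $\alpha_k$ so that in addition $p_{k+1}$ has label $U(s_k)$ and lies outside $C(s_k)$. Finally, pick $b_{k+1}\in(\alpha_k,b_k)$.

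Let $t$ be the closure of $\bigcup_kp_k$ in $\R$. It is a limit node, and $\rho(t)\leq b_{k+1}<b_k$ for all $k$. The pair $(r(t),n(t))$ was treated at some stage $k$. That stage was successful, because $t$ itself was a candidate. Thus $s=s_k$ satisfies (a) and (c). The gap of $t$ at $s$ is $\alpha_k-\rho(s)>b_k-\alpha_k$, while all later gaps are at most $\rho(t)-\alpha_k<b_k-\alpha_k$. This gives (b).
\end{proof}

\subsection{The space $X$}

We work in $\ell_\infty(T;E)$ with the norm $\|x\|=\sup_tN(x(t))$. Let $P_r$ denote multiplication by the indicator function of $[o,r]$. Note that $P_rP_s=P_{r\wedge s}$.

By recursion on $t$ we define linear maps $V_t\colon E\to\ell_\infty(T;E)$ such that $V_t\xi$ is supported in $[o,t]$ and $(V_t\xi)(t)=\xi$. If $t$ is isolated, we let $V_t\xi$ vanish off $t$. Let $t$ be a limit node with steps $t_1\prec t_2\prec\cdots$. Let $u_n$ be the immediate successor of $t_n$ below $t$, and let $W_n\in\U$ be its label. The interval $[o,t)$ is the disjoint union of the points $u_n$ and the intervals $I_1=[o,t_1]$ and $I_n=(u_{n-1},t_n]$, $n\geq2$, some of which may be empty. We set
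$$(V_t\xi)(u_n)=R\xi,\qquad V_t\xi=V_{t_n}(W_n\xi)\ \text{ on }I_n.$$
In particular,
\begin{equation}\label{step}
(V_t\xi)(t_n)=W_n\xi\qquad\text{whenever $t_n$ is a limit node.}
\end{equation}
By induction, using Lemma \ref{algebra}, Proposition \ref{fibre} and \eqref{R}, we get
\begin{equation}\label{contr}
N\big((V_t\xi)(s)\big)\leq N(\xi),\qquad S\big((V_t\xi)(s)\big)\leq S(\xi)\qquad(s,t\in T).
\end{equation}
Moreover, $V_td$ is supported in the single node $t$, since $Rd=W_nd=0$. Define
$$X=\overline{\operatorname{span}}\{V_s\xi\colon s\in T,\ \xi\in E\},\qquad X_t=\overline{\operatorname{span}}\{V_s\xi\colon s\preceq t,\ \xi\in E\}.$$
Each $X_t$ is separable. The space $X$ has density continuum, since there are continuum many nodes and continuum many of them are isolated.

\begin{lemma}\label{sections}
Let $x\in X$.
\begin{itemize}
\item[(a)] For every $\varepsilon>0$, the set $\{s\colon N(x(s))\geq\varepsilon\}$ is covered by finitely many intervals $[o,t]$.
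\item[(b)] $P_rx\in X_r$ for all $r\in T$.
\item[(c)] If $t$ is a limit node and $\xi=x(t)$, then $x(s)-(V_t\xi)(s)\to0$ as $s\uparrow t$.
\item[(d)] The functions $N\circ x$ and $S\circ x$ are upper semicontinuous on $T$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) follows by approximating $x$ by a finite sum of vectors $V_t\xi$.

For (b), we show by induction on $t$ that $P_rV_t\xi\in X_r$ for all $r$ and $\xi$. This is trivial if $t\preceq r$. Otherwise we may replace $r$ by $r\wedge t$ and assume that $r\prec t$. If $t$ is isolated, then $P_rV_t\xi=0$. If $t$ is a limit node, choose $n$ with $r\preceq t_n$. Then, with the convention $P_{u_0}=0$,
$$P_rV_t\xi=\sum_{k\leq n}(P_r-P_rP_{u_{k-1}})V_{t_k}W_k\xi+\sum_{k<n}P_rV_{u_k}R\xi,$$
and the inductive hypothesis applies to every term.

For (c), we may assume by (b) that $x\in X_t$. If $x$ is a finite sum of vectors $V_s\eta$ with $s\preceq t$, then $x-V_t(x(t))$ vanishes on a neighbourhood of $t$. The general case follows by uniform approximation. Part (d) follows from (c) and \eqref{contr}.
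\end{proof}

For a limit node $t$ and $r\prec t$, let $Y(r,t)$ be the space of all $y\in X$ supported in $(r,t]$. Let $Y_0(r,t)$ be its subspace of vectors with $y(t)=0$. The next lemma isolates the part of a functional which is concentrated at $t$.

\begin{lemma}\label{atom}
Let $f\in X^*$ and let $t$ be a limit node.
\begin{itemize}
\item[(a)] There is a unique $f^t\in E^*$ with the following property: for every $\varepsilon>0$ and all sufficiently large $r\prec t$,
\begin{equation}\label{conc}
|f(y)-f^t(y(t))|\leq\varepsilon\|y\|\qquad\text{for all }y\in Y(r,t).
\end{equation}
Moreover, $\|f^t\|\leq\|f\|$.
\item[(b)] For all but countably many immediate successors $u$ of $t$, the functional $f$ vanishes on every $x\in X$ supported in $T_u$.
\end{itemize}
\end{lemma}
\begin{proof}
If $y_1,\dots,y_n$ are disjointly supported vectors in the unit ball of $X$, then $\sum_k|f(y_k)|\leq\|f\|$. This gives (b).

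Let $\kappa(r)$ be the norm of $f$ on $Y_0(r,t)$. It is a nonincreasing function of $r$, and we claim that it tends to $0$ as $r\uparrow t$. Suppose instead that $\kappa>c>0$. By Lemma \ref{sections}(c), each $y\in Y_0(r,t)$ is the norm limit of $P_{r'}y$ as $r'\uparrow t$. So for every $r\prec t$ there is a vector $y$ in the unit ball, supported in some $(r,r']$ with $r'\prec t$, such that $f(y)>c$. Iterating, we obtain infinitely many such vectors with disjoint supports, which is impossible.

If $r\preceq r'\prec t$, the vectors $(I-P_r)V_t\xi$ and $(I-P_{r'})V_t\xi$ differ by an element of $Y_0(r,t)$ of norm at most $N(\xi)$. Hence the limit
$$f^t(\xi)=\lim_{r'\uparrow t}f\big((I-P_{r'})V_t\xi\big)$$
exists, and $\|f^t\|\leq\|f\|$. For $y\in Y(r,t)$, the vector $y-(I-P_{r'})V_t(y(t))$ belongs to $Y_0(r,t)$ and has norm at most $2\|y\|$. So \eqref{conc} holds with $\varepsilon=2\kappa(r)$. Uniqueness is clear.
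\end{proof}

\subsection{The two renormings}

The first renorming is built from $N$, and the second from $S$ and $R$.

\begin{proposition}\label{smooth}
The space $X$ has an equivalent smooth norm.
\end{proposition}
\begin{proof}
Let $K=\{m\in\ell_1(T)\colon m\geq0,\ m(T)\leq1\}$, which is weak$^*$ compact in $C_0(T)^*$. Define $\Theta\colon K\to[0,1]$ by
$$\Theta(m)=\sum_{k=1}^\infty2^{-k}\sum_{u\in\Gamma_k}m(T_u)^2.$$
The sets $T_u$ in this formula are open, so $\Theta$ is lower semicontinuous.

The numbers $m(T_u)$ with $u$ isolated determine $m$. Indeed, for a limit node $t$ we have $m(T_t)=\lim_nm(T_{u_n})$, where the $u_n$ are isolated and increase to $t$. For any node $t$ we have $m(\{t\})=m(T_t)-\sum_um(T_u)$, where $u$ runs over the immediate successors of $t$. It follows that $\Theta$ is strictly convex. Put
$$\Phi(m,x)=\sum_{t\in T}m(\{t\})N(x(t))^2-\Theta(m),\qquad m\in K,\ x\in X.$$
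As a function of $x$, this is convex, G\^ateaux differentiable by dominated convergence, and Lipschitz on bounded sets uniformly in $m$.

Fix $x$. By Lemma \ref{sections}(a) and (d), the sets $\{N\circ x\geq\varepsilon\}$ with $\varepsilon>0$ are compact. So $(N\circ x)^2$ is a uniform limit of positive linear combinations of indicators of compact sets. Since $m\mapsto m(H)$ is upper semicontinuous on $K$ for every compact $H$, so is $\Phi(\cdot,x)$. Being strictly concave, it has a unique maximizer.

By Lemma \ref{max}, $G(x)=\max_m\Phi(m,x)$ is convex, continuous and G\^ateaux differentiable. It is even, $G(0)=0$, and $G(x)\geq\|x\|^2-1$. We conclude by (F4).
\end{proof}

\begin{proposition}\label{rotund}
The space $X$ has an equivalent strictly convex norm.
\end{proposition}
\begin{proof}
Let $\{\chi_n\}\subset E^*$ separate the points of $E$. For $k,n\in\N$ and $q\in\mathbb Q$, consider the following two families of seminorms, both indexed by $u\in\Gamma_k$:
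$$x\mapsto|\chi_n(x(u))|\qquad\text{and}\qquad p_{u,q}(x)=\sup\{S(x(s))\colon s\in T_u,\ \rho(s)\leq q\},$$
where $\sup\emptyset=0$. An interval $[o,t]$ meets $T_u$ for at most one $u\in\Gamma_k$. So, by Lemma \ref{sections}(a), these countably many equicontinuous families take values in $c_0(\Gamma_k)$. In order to apply Lemma \ref{day}, suppose that all these seminorms are constant on $[x,y]$ and that $z=y-x\neq0$.

The families of the first kind show that $z$ vanishes at all isolated nodes. Let $t$ be a minimal node with $z(t)\neq0$. It is a limit node. Applying Lemma \ref{sections}(c) along the isolated nodes $u_n$ from the definition of $V_t$, we get $Rz(t)=0$. Thus $z(t)$ is a nonzero multiple of $d$. By Lemma \ref{algebra}(b), the function $w\mapsto S(w(t))$ is constant on no nondegenerate subsegment of $[x,y]$.

All vectors $w\in[x,y]$ agree on $[o,t)$. By Lemma \ref{sections}(d), they all satisfy
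$$S(w(t))\geq\beta:=\limsup_{s\uparrow t}S(x(s)).$$
We may therefore fix $w\in[x,y]$ and a number $\gamma$ with $\beta<\gamma<S(w(t))$. Cover the set $\{s\colon S(w(s))>\gamma\}$ by finitely many intervals $[o,s_j]$.

Choose an isolated node $u\prec t$ so large that $S\circ w\leq\gamma$ on $[u,t)$, and that $u\succ t\wedge s_j$ whenever $s_j\not\succeq t$. Choose a rational $q>\rho(t)$ so close to $\rho(t)$ that $\rho>q$ on $(t,s_j]$ whenever $s_j\succ t$. This is possible because each such interval has a first node. Then $t$ is the only node $s\in T_u$ with $\rho(s)\leq q$ and $S(w(s))>\gamma$. Hence $p_{u,q}(w')=S(w'(t))$ for all $w'$ close to $w$. It follows that $p_{u,q}$ is not constant on $[x,y]$, a contradiction.
\end{proof}

\subsection{Proofs of the Main Theorems}

We now consider an arbitrary smooth norm in $X$. The main step is to find a node at which its derivatives respect the operators in $\U$.

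\begin{proposition}\label{invariant}
Let $\tn{\cdot}$ be an equivalent smooth norm in $X$, and let $Jx$ denote its derivative at $x\neq0$. There is a limit node $t$ such that $(Jx)^t$ vanishes on $E_0$ for every $x\in X_t$ with $x(t)\in\{\xi_0,\xi_1,\xi_2,\xi_3\}$.
\end{proposition}
\begin{proof}
We may assume that $\tn{\cdot}\leq\|\cdot\|$, so that $\|Jx\|\leq1$ for all $x\neq 0$. Suppose that the statement fails. By Lemma \ref{algebra}(c), for every limit node $t$ there are $i\in\{0,1,2,3\}$, $U\in\U_i$ and $x_t\in X_t$ with $x_t(t)=\xi_i$, such that
$$f_t=Jx_t\quad\text{and}\quad\lambda_t=(f_t)^t\qquad\text{satisfy}\qquad\lambda_t\circ U\neq\lambda_t.$$
We reach a contradiction in three steps.

\medskip\noindent\textbf{1.- The data attached to a limit node}\smallskip

For each limit node $t$ we make the following choices, in this order.
\begin{itemize}
\item[-] A vector $\eta$ from a fixed countable dense subset of the unit ball of $E$, and a rational $\varepsilon>0$, such that
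\begin{equation}\label{jump}
|\lambda_t(U\eta)-\lambda_t(\eta)|>4\varepsilon.
\end{equation}
\item[-] A node $r_0\prec t$ such that
\begin{equation}\label{c1}
|f_t(y)-\lambda_t(y(t))|\leq\varepsilon\|y\|\qquad\text{for }y\in Y(r_0,t).
\end{equation}
We put $h_t=(I-P_{r_0})V_t\eta$, so that $\|h_t\|\leq1$.
\item[-] By (F1), a rational $\delta>0$ such that, for $g\in X^*$,
\begin{equation}\label{smul}
\tn{g}^*\leq1\ \text{ and }\ g(x_t)\geq\tn{x_t}-5\delta\quad\Longrightarrow\quad|g(h_t)-f_t(h_t)|<\varepsilon.
\end{equation}
\item[-] An integer $M\geq\|x_t\|$.
\item[-] By Lemmas \ref{atom}(a) and \ref{sections}(c), a node $r=r(t)\in[r_0,t)$ such that
\begin{align}
|f_t(y)-\lambda_t(y(t))|&\leq\tfrac{\delta}{M}\|y\|&&\text{for }y\in Y(r,t),\label{c2}\\
N\big(x_t(s)-(V_t\xi_i)(s)\big)&\leq\delta&&\text{for }s\in(r,t].\label{c3}
\end{align}
\end{itemize}
Let $U(t)=U$, and let $C(t)$ be the countable set of exceptional successors given by Lemma \ref{atom}(b) for $f_t$ and $t$.

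\medskip\noindent\textbf{2.- Two nodes with the same data}\smallskip

Fix $r\in T$. The interval $[o,r]$ is countable and $X_r$ is separable. So the limit nodes $t$ with $r(t)=r$ can be divided into countably many classes in such a way that any two nodes $s,t$ in one class have the same $i,U,\eta,\varepsilon,r_0,\delta,M$, and satisfy
\begin{equation}\label{class}
\|P_rx_s-P_rx_t\|\leq\delta,\qquad\big|\tn{x_s}-\tn{x_t}\big|\leq\delta,\qquad|\lambda_s(U\eta)-\lambda_t(U\eta)|\leq\varepsilon.
\end{equation}
Number these classes for each $r$, and let $n(t)$ be the number of the class of $t$.

Let $s\prec t$ be given by Lemma \ref{press}. They belong to the same class, and $r_0\preceq r\prec s$. The limit node $s$ is a step of $t$, and its immediate successor below $t$ has label $U$ and lies outside $C(s)$. By \eqref{step} and the definition of $C(s)$,
\begin{equation}\label{link}
(V_t\xi)(s)=U\xi\quad(\xi\in E),\qquad f_s(y)=f_s(P_sy)\quad(y\in X_t).
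\end{equation}

\medskip\noindent\textbf{3.- Comparison of the two derivatives}\smallskip

We first show that $f_s$ almost norms $x_t$. Put $y=(P_s-P_r)(x_t-x_s)\in Y(r,s)$. Then $\|y\|\leq2M$ and $y(s)=x_t(s)-\xi_i$. Since $(V_t\xi_i)(s)=U\xi_i=\xi_i$, inequality \eqref{c3} gives $N(y(s))\leq\delta$. Inequality \eqref{c2} for the node $s$ now yields $|f_s(y)|\leq3\delta$. By \eqref{link} and \eqref{class},
$$f_s(x_t)=f_s(x_s)+f_s\big(P_r(x_t-x_s)\big)+f_s(y)\geq\tn{x_s}-4\delta\geq\tn{x_t}-5\delta.$$
It follows from \eqref{smul} that
$$|f_s(h_t)-f_t(h_t)|<\varepsilon.$$

On the other hand, $h_t\in Y(r_0,t)$ takes the value $\eta$ at $t$, while $P_sh_t\in Y(r_0,s)$ takes the value $U\eta$ at $s$. Using \eqref{c1} for both nodes, together with \eqref{link}, we obtain
$$|f_t(h_t)-\lambda_t(\eta)|\leq\varepsilon,\qquad|f_s(h_t)-\lambda_s(U\eta)|\leq\varepsilon.$$
The last three inequalities and \eqref{class} give $|\lambda_t(U\eta)-\lambda_t(\eta)|<4\varepsilon$. This contradicts \eqref{jump}.
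\end{proof}

Informally, Proposition \ref{invariant} says that the value of a vector at $t$ can be moved from $\xi_0$ to any of $\xi_1,\xi_2,\xi_3$ at no cost in norm. Averaging the three moves will produce a segment in the sphere.

\begin{proof}[Proof of Theorem \ref{A}]
We first check that $X$ is Asplund. A separable subspace $Y\subset X$ is supported in a countable set $H\subset T$. By Lemma \ref{sections}(a) and (d), every function $N\circ x$ attains its supremum. So each $x\in Y$ attains its norm at a functional of the form $y\mapsto\lambda(y(t))$, with $t\in H$ and $N^*(\lambda)\leq1$. These functionals form a norm separable set, since $E^*$ is separable. By (F5), $Y^*$ is separable.

Parts (i) and (ii) are Propositions \ref{smooth} and \ref{rotund}. For (iii), let $\tn{\cdot}$ be an equivalent smooth norm, and let $t$ be given by Proposition \ref{invariant}. Put $x_0=V_t\xi_0$ and $e=V_td\neq0$. We will show that $\tn{\cdot}$ is constant on $[x_0,x_0+e]$.

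The vector $e$ is supported in $\{t\}$ and $d\in E_0$. So \eqref{conc} gives $(Jx_0)(e)=(Jx_0)^t(d)=0$. Therefore $\tn{x_0+\tau e}\geq\tn{x_0}$ for all $\tau$, and it remains to prove that
\begin{equation}\label{goal}
\tn{x_0+e}\leq\tn{x_0}.
\end{equation}

Fix $r\prec t$ and $i\in\{1,2,3\}$, and put
$$Z_i=\{z\in x_0+Y(r,t)\colon z(t)=\xi_i\}.$$
This set contains $x_0+(I-P_r)V_t(\xi_i-\xi_0)$. It is a translate of the closed subspace $Y_0(r,t)$, and it does not contain $0$. We claim that
\begin{equation}\label{inf}
\inf_{z\in Z_i}\tn{z}\leq\tn{x_0}.
\end{equation}
By (F2), there is a minimizing sequence $\{z_n\}\subset Z_i$ such that the norms $\varepsilon_n$ of the functionals $g_n=Jz_n$ on $Y_0(r,t)$ tend to $0$. The vectors $y_n=x_0-z_n\in Y(r,t)$ form a bounded sequence, and $y_n(t)=\xi_0-\xi_i\in E_0$. By the choice of $t$ we have $(g_n)^t(y_n(t))=0$. Applying \eqref{conc} to $(I-P_{r'})y_n$, we get
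$$|g_n(y_n)|=\lim_{r'\uparrow t}|g_n(P_{r'}y_n)|\leq\varepsilon_n\|y_n\|,$$
because $P_{r'}y_n\in Y_0(r,t)$. Hence $\tn{x_0}\geq g_n(x_0)\geq\tn{z_n}-\varepsilon_n\|y_n\|$, and \eqref{inf} follows.

Let $0<\varepsilon<1$. By \eqref{inf} we may choose a point of norm at most $\tn{x_0}+\varepsilon$ in each of $Z_1,Z_2,Z_3$. Let $w_r$ be the average of these three points. Then $\tn{w_r}\leq\tn{x_0}+\varepsilon$ and $w_r(t)=\xi_0+d$, so
$$w_r-(x_0+e)\in Y_0(r,t).$$
These differences are bounded independently of $r$. By \eqref{conc}, they tend weakly to $0$ as $r\uparrow t$. Since the norm is weakly lower semicontinuous, $\tn{x_0+e}\leq\tn{x_0}+\varepsilon$. This proves \eqref{goal}, and so $\tn{\cdot}$ is not strictly convex.
\end{proof}

The second theorem follows because smoothness is preserved by countable sums.

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that a strictly convex equivalent norm $\nu$ is the limit of smooth norms $\nu_n$. We may assume that $\frac12\nu\leq\nu_n\leq2\nu$ for all $n$. Then $\mu=(\sum_n2^{-n}\nu_n^2)^{1/2}$ is an equivalent norm, and it is smooth by dominated convergence. If $\mu$ is constant on a segment, then so is every $\nu_n$, and hence so is $\nu$. Thus $\mu$ is also strictly convex, which contradicts Theorem \ref{A}(iii).

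Smooth norms exist by Theorem \ref{A}(i). By Theorem \ref{A}(ii), we may fix a strictly convex equivalent norm $\nu$. Every equivalent norm $p$ is the limit, as $\varepsilon\downarrow0$, of the strictly convex norms $(p^2+\varepsilon\nu^2)^{1/2}$. So the closure of the set of smooth norms is disjoint from a dense set, and it has empty interior.
\end{proof}

\end{document}
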